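\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\tb}{\operatorname{tb}}

\begin{document}

\title[Smoothly inseparable tame Cantor sets]{Smoothly inseparable tame Cantor sets and the genus function of 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Tame Cantor set, exotic smooth structure, symplectic 4-manifold, minimal genus, scalar curvature}

\begin{abstract}
In every closed simply connected smooth 4-manifold, we construct a topologically tame Cantor set no two points of which are separated by a smooth 3-sphere in the complement. In particular, the theorem of Bing and McMillan on covering Cantor sets by small disjoint PL balls fails in the remaining dimension four. The complement of our Cantor set is exhausted by domains in closed symplectic 4-manifolds, and it satisfies the adjunction inequality for a prescribed characteristic class. As applications, we show that deleting a tame Cantor set can raise the minimal genus function above any given norm, and that tame Cantor sets in $S^4$ have continuum many diffeomorphism types of complements. We also obtain such a complement with no complete metric of non-negative scalar curvature.
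\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Embeddings of the Cantor set are among the oldest objects of geometric topology. A Cantor set in an $n$-manifold is called \emph{tame} if, for every $\varepsilon>0$, it lies in the interior of a finite disjoint union of locally flat $n$-balls of diameter less than $\varepsilon$. In $S^n$, this means that a homeomorphism of $S^n$ carries it to the middle-thirds set in a straight segment (\cite{Bi61, Os66}). In 1921, Antoine \cite{An21} found a Cantor set in $S^3$ which is not tame, and Blankinship \cite{Bl51} extended his construction to higher dimensions. These examples are detected by the fundamental group of the complement.

For $n\neq 4$, the fundamental group is the only obstruction, even in the PL category. Bing \cite{Bi61} for $n=3$ and McMillan \cite{Mc64} for $n\geq5$ proved that a Cantor set in $\R^n$ with uniformly locally simply connected complement can be covered by small disjoint PL balls. Shtan'ko extended the theory to compacta of codimension at least three, and for $n=4$ he reduced the taming problem to an open four-dimensional Poincar\'e conjecture (\cite{Sh76}). Since the work of Freedman \cite{Fr82} and Quinn \cite{Qu82}, high-dimensional methods have been available for topological 4-manifolds. They do not produce PL or smooth balls, and so they leave the following question.

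\begin{ques}\label{q:main}
Can every tame Cantor set in $S^4$ be covered by small disjoint smooth (or PL) balls? Can it at least be divided into two non-empty parts by a smooth 3-sphere?
\end{ques}

Gauge theory has revealed many exotic phenomena for larger closed sets. De Michelis and Freedman \cite{DF92} found uncountably many exotic $\R^4$'s in $S^4$. Gompf \cite{Go17} controlled the minimal genus function of open 4-manifolds by replacing 2-handles with Casson handles inside them. The sets deleted in these constructions are far from totally disconnected. Abstract exotic smoothings of the complement of a tame Cantor set are also known; see Meni\~no Cot\'on--Schweitzer \cite{MS18}. We have not found an answer to Question~\ref{q:main} in the literature.

In this paper, we answer both parts of the question negatively. Our Cantor sets are topologically standard, but they resist smooth spheres as Antoine's necklace resists topological ones.

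\subsection{The main theorem}
Let $X$ be a closed simply connected 4-manifold and $C\subset X$ a Cantor set. A closed connected hypersurface in $X\setminus C$ is said to \emph{separate} $C$ if both of its sides meet $C$. Recall that $\kappa\in H^2(X;\Z)$ is \emph{characteristic} if it reduces to $w_2(X)$.

\begin{thm}\label{main}
Let $X$ be a closed, oriented, simply connected smooth $4$-manifold and $\kappa\in H^2(X;\Z)$ a characteristic class. Then there exists a tame Cantor set $C\subset X$ with the following properties.
\begin{enumerate}
\item Every compact subset of $X\setminus C$ has a neighborhood which embeds smoothly, preserving orientation, in a closed symplectic $4$-manifold with $b^+>1$.
\item No closed connected smooth hypersurface in $X\setminus C$ which admits a metric of positive scalar curvature separates $C$.
\item If $\Sigma\subset X\setminus C$ is a closed connected oriented smooth surface with $[\Sigma]\neq0$ in $H_2(X;\Z)$ and $\Sigma\cdot\Sigma\geq0$, then
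\[
2g(\Sigma)-2\geq \Sigma\cdot\Sigma+|\langle\kappa,[\Sigma]\rangle| .
\]
\end{enumerate}
\end{thm}

The proof starts from a homeomorphism between a connected sum $X\#Q$ and a symplectic manifold. We make the homeomorphism smooth on larger and larger subsets of $X$, at the cost of enlarging $Q$ by blow-ups and symplectic sums. The key step is Theorem~\ref{cut}, which makes it smooth near a substitute for any given hypersurface. This allows us to cut the non-smooth locus into arbitrarily small pieces, each of which keeps a summand with $b^+>0$.

\subsection{Topological applications}

\subsubsection{Cantor sets and arcs in $S^4$}
Taking $X=S^4$ gives the answer to Question~\ref{q:main}.

\begin{cor}\label{insep}
There exists a tame Cantor set $C\subset S^4$ which is separated by no smooth $3$-sphere in $S^4\setminus C$. Any smooth or PL ball whose boundary misses $C$ contains either all of $C$ or none of it.
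\end{cor}

The complements of all tame Cantor sets in $S^4$ are homeomorphic. Since inseparability can be recognized locally, we can distinguish many of them smoothly.

\begin{thm}\label{continuum}
There exist continuum many tame Cantor sets in $S^4$ with pairwise non-diffeomorphic complements.
\end{thm}

We also see that the complement of an exotic $\R^4$ in $S^4$ can be very small.

\begin{cor}\label{arc}
There exists a topologically flat arc in $S^4$ whose complement is an exotic $\R^4$.
\end{cor}

\subsubsection{The minimal genus function}
Any locally flat surface can be pushed off a tame Cantor set by a small homeomorphism. Hence deleting such a set has no effect on topological minimal genera. The smooth minimal genera, on the other hand, can be made as large as one likes.

\begin{thm}\label{genus}
Let $X$ be a closed simply connected smooth $4$-manifold and $\|\cdot\|$ a norm on $H_2(X;\R)$. Then there exists a tame Cantor set $C\subset X$ such that
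\[
g(\Sigma)\geq\|[\Sigma]\|
\]
for every closed connected oriented smooth surface $\Sigma\subset X\setminus C$.
\end{thm}

For instance, given $g$, some tame Cantor set in $\CP^2$ meets every homologically non-trivial smooth surface of genus at most $g$.

\subsection{An application to scalar curvature}
The complement of the middle-thirds set in $S^4$ is diffeomorphic to the universal cover of $(S^1\times S^3)\#(S^1\times S^3)$. It therefore has a complete metric of uniformly positive scalar curvature. Our examples behave differently.

\begin{thm}\label{psc}
For the Cantor set $C$ in Theorem~\ref{main}, the manifold $X\setminus C$ has no complete metric of non-negative scalar curvature.
\end{thm}

The simple connectivity of $X$ enters the construction only in its first step. This suggests the following question.

\begin{ques}
Does every closed oriented smooth 4-manifold contain a tame Cantor set satisfying Theorem~\ref{main}(1)?
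\end{ques}

\subsection*{Organization}
Section~\ref{s:review} collects the results which we quote. In Section~\ref{s:model}, we introduce symplectic models and establish their basic properties. Section~\ref{s:cut} is devoted to the cutting theorem. We prove Theorem~\ref{main} in Section~\ref{s:main} and the applications in Section~\ref{s:app}.

\section{Review of topological and symplectic 4-manifolds}\label{s:review}

All manifolds are oriented, and homeomorphisms and embeddings between 4-manifolds preserve orientation. Manifolds and submanifolds are smooth unless they are called topological or flat, and corners are rounded without comment. A \emph{flat ball} is a topologically embedded 4-ball with bicollared boundary. We write $\nu(\cdot)$ for a tubular or regular neighborhood.

\subsection{Topological 4-manifolds}

\begin{thm}[\cite{Fr82, FQ90, Bo86}]\label{freedman}
\leavevmode
\begin{enumerate}
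\item Every odd unimodular form is realized by a closed simply connected topological $4$-manifold with either value of the Kirby--Siebenmann invariant. If two closed simply connected topological $4$-manifolds have the same Kirby--Siebenmann invariant, then every isometry of their intersection forms is induced by a homeomorphism.
\item Every homology $3$-sphere bounds a compact contractible topological $4$-manifold $\Delta$. Any compact simply connected topological $4$-manifold with the same boundary is homeomorphic rel boundary to $\Delta\#Q$ for some closed simply connected topological $Q$.
\end{enumerate}
\end{thm}

\begin{thm}[{\cite[2.2.2]{Qu82}, \cite[8.1]{FQ90}}]\label{quinn}
Let $j\leq 2$, and let $f$ be a homeomorphism from $D^j\times\R^{4-j}$ to a smooth $4$-manifold which is a diffeomorphism near the boundary. Then $f$ is isotopic to a homeomorphism which is a diffeomorphism near $g(D^j\times0)$. Here $g$ is the identity if $j\leq1$, and is the end of a topological ambient isotopy if $j=2$. Both isotopies have compact support and are fixed near the boundary.
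\end{thm}

We also need a special case of Kreck's stable classification.

\begin{prop}\label{kreck}
Let $\pi$ be the fundamental group of a compact connected $3$-manifold. Let $S$ and $U$ be compact connected topological $4$-manifolds, with maps $s\colon S\to B\pi$ and $u\colon U\to B\pi$ inducing isomorphisms on $\pi_1$. Let $f\colon\partial S\to\partial U$ be an orientation-preserving homeomorphism such that $u\circ f\simeq s|_{\partial S}$. Then $f$ extends to a homeomorphism
\[
S\#Q\longrightarrow U\#\CP^2\#k(S^2\times S^2)
\]
for some $k$ and some closed simply connected topological $4$-manifold $Q$.
\end{prop}

\begin{proof}
By the prime decomposition and the sphere theorem, $\pi$ is a free product of groups of cohomological dimension at most three and finite groups acting freely on a homotopy 3-sphere. Thus $H_4(\pi;\Z)=0$, and the oriented topological bordism group of $B\pi$ in dimension four is detected by the signature and the Kirby--Siebenmann invariant. We can therefore choose a closed simply connected $Q_0$ with odd form such that $S\#Q_0$ and $U\#\CP^2$ are bordant over $B\pi$ relative to $f$. Their universal covers are not spin, so both have normal 1-type $B\pi\times B\mathrm{STop}$. The conclusion follows from \cite[Theorem~2]{Kr99} in the topological category.
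\end{proof}

\subsection{Symplectic 4-manifolds}
A \emph{Weinstein domain} will mean a compact connected symplectic 4-manifold with convex boundary built from Weinstein handles of index at most two. Stein domains and the disk cotangent bundle $D^*T^2$ are examples. This class is closed under boundary connected sum, and under attaching a 2-handle along a Legendrian knot with any framing smaller than the contact framing (\cite{El90, We91, Go98}).

\begin{thm}\label{symp}
\leavevmode
\begin{enumerate}
\item \textup{(\cite[Theorem~1.13]{EMM22})} Every closed connected contact $3$-manifold has a simply connected strong symplectic cap.
\item \textup{(\cite[Lemma~1.6]{Go95})} Disjoint Lagrangian tori in a closed symplectic $4$-manifold whose real homology classes are linearly independent become symplectic after a perturbation of the symplectic form.
\item \textup{(\cite[Theorem~1.4]{Go95})} The sum of two symplectic $4$-manifolds along symplectic tori of square zero and equal area is symplectic. The forms are unchanged outside small neighborhoods of the tori.
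\end{enumerate}
\end{thm}

Gauge theory enters only through the next theorem. It combines Taubes' non-vanishing theorem \cite{Ta94} with the vanishing theorem for Seiberg--Witten invariants (\cite{Wi94}, see also \cite{KM07}) and the adjunction inequality (\cite{KM94, MST96}, and \cite{FS95} for spheres).

\begin{thm}\label{sw}
Let $Z$ be a closed simply connected symplectic $4$-manifold with $b^+(Z)>1$.
\begin{enumerate}
\item If a closed connected hypersurface divides $Z$ into two parts with $b^+>0$, then it admits no metric of positive scalar curvature.
\item If $\Sigma\subset Z$ is a closed connected surface with $[\Sigma]\neq0$ and $\Sigma\cdot\Sigma\geq0$, then $2g(\Sigma)-2\geq\Sigma\cdot\Sigma+|\langle c_1(Z),[\Sigma]\rangle|$.
\end{enumerate}
\end{thm}

\section{Symplectic models}\label{s:model}

\subsection{Blocks}
Let $Z$ be a closed symplectic 4-manifold. A \emph{modification} of $Z$ in an open set is a finite sequence of small symplectic blow-ups and sums as in Theorem~\ref{symp}(3), all performed in that set. We keep the same names for $Z$ and its subsets after a modification.

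\begin{defn}
A \emph{block} is a compact simply connected topological 4-manifold $P\subset Z$ whose boundary is a bicollared 3-sphere. We write $\widehat P$ for $P$ capped off with a ball. The block is \emph{active} if its interior contains a symplectic torus $T$ of square zero such that $P\setminus T$ is simply connected.
\end{defn}

The torus in an active block meets some closed surface algebraically once, because its meridian is null-homotopic in $P\setminus T$. Hence an active block has $b^+>0$.

Attach three Weinstein 2-handles to $D^*T^2$ along Legendrian knots which represent the two base circles and the fiber circle in $\pi_1(\partial D^*T^2)=\Z^3$. Denote the result by $G$. The zero section is a Lagrangian torus in $G$ with simply connected complement. The group $H_2(G;\Z)$ has a basis consisting of this torus and a class meeting it once. Therefore $b^\pm(G)=1$ and $\partial G$ is a homology sphere.

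\begin{lem}\label{supply}
Let $P$ be an active block, let $R_1,\dots,R_p$ be Weinstein domains \textup{(}$p\geq0$\textup{)}, and let $l\geq1$. After a modification in $\Int P$, it is still an active block, and its interior contains disjoint smoothly embedded copies of $R_1,\dots,R_p$ and $l$ copies $G_1,\dots,G_l$ of $G$. The complement of their union in $P$ is simply connected, and the torus in each $G_j$ is symplectic.
\end{lem}

\begin{proof}
Glue a simply connected cap to $R_1\natural\cdots\natural R_p\natural G_0\natural\cdots\natural G_l$, where $G_0$ is one more copy of $G$. We obtain a closed symplectic manifold $Z'$. Shrink the summands slightly so that they are disjoint. Their complement is the cap with 3-handles attached, and hence is simply connected.

The tori $T_j\subset G_j$ are linearly independent, so we can make them symplectic by Theorem~\ref{symp}(2). Rescale $Z'$ and sum it with $Z$ along $T_0$ and the torus $T\subset P$. Both $P\setminus T$ and $G_0\setminus T_0$ are simply connected, and the boundary of a Weinstein domain carries its fundamental group. The assertions now follow from van Kampen's theorem.
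\end{proof}

\begin{cor}\label{split}
Let $P$ be an active block and $l\geq1$. Each of the following can be achieved by a modification in $\Int P$.
\begin{enumerate}
\item The block $P$ is the union of a ball with $l$ holes and $l$ disjoint active blocks.
\item The block $P$ contains an exceptional sphere, and $b^\pm(P)\geq l$.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Lemma~\ref{supply} with $p=0$. One more blow-up gives (2).

For (1), put $D=P\setminus\bigcup_j\Int G_j$, and let $\Delta_j$ be a contractible topological manifold with boundary $-\partial G_j$. Drill $l$ arcs out of $D$ to make its boundary connected. By Theorem~\ref{freedman}(2), the result is homeomorphic rel boundary to $(B^4\natural\Delta_1\natural\cdots\natural\Delta_l)\#Q$. Restoring the arcs gives
\[
D\cong B^4\#(\Delta_1\#Q)\#\Delta_2\#\cdots\#\Delta_l
\]
rel boundary. The $l$ connected sum spheres bound blocks containing $G_1,\dots,G_l$ respectively, and these blocks are active.
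\end{proof}

\subsection{Definition and existence}
From now on, we fix $X$ and $\kappa$ as in Theorem~\ref{main}. A \emph{domain} is a compact, possibly empty, codimension-zero submanifold of $X$.

\begin{defn}
A \emph{model} $(Z,h)$ of a domain $M$ consists of a closed symplectic 4-manifold $Z$, finitely many disjoint flat balls $B_i\subset X\setminus M$, and a topological embedding
\[
h\colon X\setminus\bigcup_i\Int B_i\longrightarrow Z
\]
satisfying the following conditions.
\begin{itemize}
\item The map $h$ is a smooth embedding on a neighborhood of $M$.
\item The manifold $Z$ is obtained from the image of $h$ by attaching a block along each sphere $h(\partial B_i)$.
\item Every component of $X\setminus M$ contains an \emph{active ball}, that is, a ball $B_i$ whose block is active.
\end{itemize}
A model $(Z',h')$ of a domain $M'\supset M$ \emph{extends} $(Z,h)$ if $Z'$ is a modification of $Z$ away from $h(M)$ and $h'=h$ near $M$.
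\end{defn}

In a model, $Z$ is the topological connected sum of $X$ and the capped blocks. In particular, $Z$ is simply connected, $h$ induces an isometric injection $H_2(X;\Z)\to H_2(Z;\Z)$, and $h^*c_1(Z)$ is a class in $H^2(X;\Z)$.

\begin{lem}\label{move}
Any model of $M$ extends to a model of $M$ with arbitrarily many active balls in each component of $X\setminus M$. Moreover, each ball can be placed in an arbitrarily small neighborhood of a prescribed point of its component.
\end{lem}

\begin{proof}
The first assertion is Corollary~\ref{split}(1). For the second, compose $h$ with a homeomorphism of $X$ which is supported away from $M$ and which shrinks and moves the balls.
\end{proof}

\begin{lem}\label{start}
The empty domain has a model with $h^*c_1(Z)=\kappa$.
\end{lem}

\begin{proof}
The complement of a small open ball in an elliptic K3 surface is an active block. By Corollary~\ref{split}, we obtain a symplectic manifold $Z\cong\widehat P_1\#\widehat P_2$ such that $P_2$ is active, $P_1$ contains an exceptional sphere, and $b^\pm(P_1)\geq b^\pm(X)+3$. The restriction $c\in H^2(\widehat P_1;\Z)$ of $c_1(Z)$ is characteristic. It is primitive since it takes the value $\pm1$ on the exceptional sphere.

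By the classification of odd indefinite forms, $H^2(\widehat P_1;\Z)$ is isometric to $H^2(X;\Z)\oplus\Lambda$, where
\[
\Lambda=\langle-1\rangle\oplus\begin{pmatrix}0&1\\1&0\end{pmatrix}\oplus\Lambda'.
\]
Let $e,x,y$ be the standard basis of the first two summands, and let $\lambda'\in\Lambda'$ be characteristic. The vector $\lambda=e+2x+2ny+\lambda'$ is primitive and characteristic. As $n$ varies, $\lambda^2$ takes every value congruent to $\sigma(\Lambda)$ modulo $8$. We can thus arrange $\kappa^2+\lambda^2=c^2$.

Wall \cite{Wa62} proved that the isometry group of a unimodular lattice with $b^\pm\geq2$ acts transitively on the primitive characteristic vectors of a given square. Hence we may assume that the isometry takes $c$ to $\kappa+\lambda$. By Theorem~\ref{freedman}(1), it is induced by a homeomorphism $X\#Q\to\widehat P_1$. This gives a model whose blocks are the punctured $Q$ and $P_2$.
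\end{proof}

\subsection{Extension over a 2-skeleton}
By a \emph{$1$-handlebody}, we mean a finite union of 4-dimensional 0- and 1-handles, not necessarily connected.

\begin{prop}\label{skeleton}
Let $(Z,h)$ be a model of $M$. Then there exist a domain $M'$ with $M\subset\Int M'$, a $1$-handlebody $K\subset X\setminus M$, and a homeomorphism $g$ of $X$ such that:
\begin{enumerate}
\item $g$ is isotopic to the identity through homeomorphisms fixing $M$ pointwise;
\item $X\setminus\Int M'\subset g(K)$;
\item each component of $X\setminus M$ contains exactly one component of $X\setminus M'$;
\item $(Z,h)$ extends to a model $(Z,h')$ of $M'$ with $h'^*c_1(Z)=h^*c_1(Z)$.
\end{enumerate}
\end{prop}

\begin{proof}
Build $X$ from a small collar neighborhood of $M$ by attaching handles in order of increasing index, and move the balls into the 4-handles. By Theorem~\ref{quinn}, we can isotope $h$ to be a smooth embedding near the cores of the 0-handles and then of the 1-handles. After each step we shrink those handles, so that $h$ is a smooth embedding near all of them. Next apply Theorem~\ref{quinn} in the 2-handles.

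Let $A$ be the union of the collar neighborhood of $M$, the handles of index at most one, and the cores of the 2-handles. We have obtained a homeomorphism $g$ satisfying (1) and an embedding $h'$, isotopic to $h$, which is a smooth embedding near $g(A)$. Let $M'$ be a domain which contains $g(A)$ in its interior, misses the balls, and lies in the open set where $h'$ is a smooth embedding.

The set $X\setminus A$ is an open regular neighborhood of the graph dual to the 3- and 4-handles. Hence the compact set $g^{-1}(X\setminus\Int M')$ lies in a 1-handlebody $K\subset X\setminus A$, which gives (2). Each component of $X\setminus M$ contains exactly one component of $X\setminus g(A)$. So we can arrange (3), before choosing $K$, by drilling out of $M'$ finitely many arcs disjoint from $g(A)$. Then every component of $X\setminus M'$ contains an active ball, and (4) holds.
\end{proof}

\section{Cutting along a hypersurface}\label{s:cut}

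The aim of this section is to prove the following theorem.

\begin{thm}\label{cut}
Let $(Z,h)$ be a model of $M$, and put $N=X\setminus\Int M$. Let $H\subset N$ be a compact connected properly embedded hypersurface, possibly closed, with a bicollar $H\times[-1,1]\subset N$ meeting $\partial N$ in $\partial H\times[-1,1]$. Then there exists a properly embedded hypersurface $V\subset H\times(-1,1)$ such that:
\begin{enumerate}
\item $V$ agrees with $H\times0$ near its boundary, and divides the bicollar into two connected parts containing $H\times\{-1\}$ and $H\times\{1\}$ respectively;
\item $(Z,h)$ extends to a model of $M\cup\nu(V)$.
\end{enumerate}
\end{thm}

\subsection{A knot in the boundary of a Mazur manifold}
We will need to attach 2-handles inside $Z$ with prescribed framings. For this purpose we use a Mazur manifold to raise the Thurston--Bennequin invariant. This device is due to Akbulut--Matveyev \cite{AM98} and was developed by Akbulut--Yasui \cite{AY13}.

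Let $W$ be the Akbulut cork. It is the contractible manifold given by a link of two unknots with linking number one, where one component is dotted and the other is 0-framed. Let $J\subset\partial W$ be a meridian of the dotted circle. By \cite{AM97}, $W$ is a Stein domain and $J$ has a Legendrian representative with $\tb=0$. A 0-framed 2-handle along $J$ cancels the 1-handle and leaves a 0-framed unknot. Thus 0-surgery on $J$ yields $S^1\times S^2$.

For $k\geq1$, let $W_k$ be the boundary connected sum of $k$ copies of $W$. Let $J_k\subset\partial W_k$ be the connected sum of the $k$ copies of $J$, and $E_k$ its exterior. The Legendrian connected sum has $\tb(J_k)=k-1$ (\cite{EH03}). Therefore the manifold
\[
R(k,m):=W_k\cup(\text{a 2-handle along $J_k$ with framing $m$})
\]
is a Weinstein domain whenever $m\leq k-2$.

\begin{lem}\label{section}
Let $H$ be a compact connected $3$-manifold and $c\subset\Int H$ a link. Let $V$ be obtained from $H$ by replacing each component of $\nu(c)$ with a copy of $E_k$, in such a way that the longitude of $J_k$ is glued to a meridian of $c$. Then $V$ embeds in $H\times(-1,1)$ so that:
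\begin{enumerate}
\item $H\setminus\nu(c)$ is included at level $0$, and the copies of $E_k$ lie in $\nu(c)\times(-1,1)$;
\item $V$ divides $H\times[-1,1]$ into two parts $S_\pm$, and the inclusions $H\times\{\pm1\}\to S_\pm$ are homotopy equivalences.
\end{enumerate}
\end{lem}

\begin{proof}
The manifold $E_k$ is obtained from a solid torus by replacing neighborhoods of $k$ parallel copies of the core with copies of $E_1$ in the stated way. So we may assume $k=1$. The construction below is local, and we describe it for one component of $c$.

Since 0-surgery on $J$ yields $S^1\times S^2$, the manifold $E_1$ is the exterior of a knot $A\subset S^1\times S^2$ whose meridian is the longitude of $J$. The knot $A$ is isotopic to a meridian of $J$, so it generates $H_1(S^1\times S^2;\Z)$.

Regard $S^1\times S^2$ as the equator of $S^1\times S^3$, and take a tubular neighborhood $A\times B^3$ meeting the equator in $A\times D^2$. Let $\Omega$ be the complement of its interior. Homotopic circles in a 4-manifold are isotopic, so $\Omega\cong S^1\times B^3$. Every diffeomorphism of $S^1\times S^2$ extends over $S^1\times B^3$ (\cite{LP72}). Hence $\Omega$ is diffeomorphic to $A\times B^3$ by a map which is the identity on the boundary; orientations play no role here.

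The hypersurface $E_1\subset\Omega$ has boundary $A\times\partial D^2$, and divides $\Omega$ into two copies of $S^1\times B^3$. Since $A$ generates the fundamental group, each copy deformation retracts to its intersection with $\partial\Omega$, which is $A\times(\text{hemisphere})$.

The gluing map extends to an identification $\nu(c)\cong A\times D^2$. Extend it to an identification of a neighborhood of $c\times0$ in $\nu(c)\times(-1,1)$ with $A\times B^3$. Replacing the pair $(A\times B^3,A\times D^2)$ with $(\Omega,E_1)$ gives the required embedding.
\end{proof}

\subsection{Proof of Theorem~\ref{cut}}
Put $\pi=\pi_1(H)$, and let $\varphi\colon H\to B\pi$ be a classifying map. By Lemma~\ref{move}, we may assume the following.
\begin{itemize}
\item Each component of $X\setminus(M\cup H\times[-1,1])$ contains an active ball.
\item Exactly three balls meet the bicollar, and they are active. One lies in $\Int H\times(-1,-\frac12)$ and has block $P_-$. The other two lie in $\Int H\times(\frac12,1)$ and have blocks $P_0$ and $P_+$.
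\end{itemize}
Let $U\subset Z$ be the union of these three blocks and the image of the punctured bicollar. It is a compact topological manifold. The map $\varphi\circ\pr_H\circ h^{-1}$ extends over the blocks to a map $u\colon U\to B\pi$ inducing an isomorphism on $\pi_1$. All modifications below are blow-ups in $\Int U$ or applications of Lemma~\ref{supply} in these blocks, so $u$ extends over them with the same property.

By a \emph{wall}, we mean a compact smooth hypersurface which agrees with $h(H\times0)$ near its boundary $h(\partial H\times0)$, lies otherwise in $\Int U$, and divides $U$ into parts
\[
U_-\supset h(H\times\{-1\})\cup P_-,\qquad U_+\supset h(H\times\{1\})\cup P_+ .
\]
We call a wall \emph{good} if it is connected, both $U_\pm$ are connected, and $u$ induces isomorphisms $\pi_1(U_\pm)\to\pi$.

We repeatedly use the following observation. Finitely many generically immersed disks become disjoint and embedded when we blow up their double points and take proper transforms. This applies to double points of either sign, since the two unoriented sheets are the coordinate lines in some oriented chart $\mathbb C^2$. Blowing up one more point of a disk produces a \emph{dual sphere}, which meets that disk once and misses the others. Deleting properly embedded disks with dual spheres does not change the fundamental group, because their meridians are null-homotopic in the complement.

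The first step is a handle exchange argument in the manner of \cite{Si65}.

\begin{claim}\label{c:wall}
After blow-ups, there is a good wall $H'$ such that $P_0\subset\Int U_+$ and $\pi_1(H')\to\pi$ is surjective.
\end{claim}

\begin{proof}
Approximate the bicollar coordinate by a function which is smooth near its zero set and has $0$ as a regular value, without changing it near $h(\partial H\times[-1,1])$. The zero set is a wall $H'$. All arcs and disks below are chosen in $\Int U$ away from the three blocks, whose removal does not affect connectivity or fundamental groups.

Transfer to $U_-$ the components of $U_+$ which miss $h(H\times\{1\})$, and then do the same with the two sides exchanged. Now $U_\pm$ are connected. Transferring neighborhoods of arcs from $U_+$ to $U_-$ makes $H'$ connected. Next, transfer neighborhoods of arcs which represent generators of $\pi_1(U_+)$, and then do the same for $U_-$. Deleting an arc does not change the fundamental group of a side, and the generator added to the other side is represented in the new wall. So both maps $\pi_1(H')\to\pi_1(U_\pm)$ are now surjective. The maps $\pi_1(U_\pm)\to\pi$ are surjective since $U_\pm\supset h(H\times\{\pm1\})$.

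Since $\pi$ is finitely presented, the kernel of $\pi_1(U_\pm)\to\pi$ is normally generated by finitely many disjoint loops in $\Int U_\pm$. All these loops bound generically immersed disks in $\Int U$ which are transverse to $H'$. After blow-ups, the disks are disjoint and embedded, and they meet $H'$ in circles.

Take an innermost circle and the subdisk $\delta$ which it bounds. Blow up a point of $\delta$ to obtain a dual sphere on the same side, and transfer a thin neighborhood of $\delta$ to the other side. The fundamental group of the first side is unchanged, and that of the second side is replaced by a quotient. The wall changes by a Dehn surgery on $\partial\delta$. Thus it stays connected and still surjects onto $\pi$, as the exterior of $\partial\delta$ does. The number of circles has decreased by one.

When no circles remain, each of the chosen loops bounds a disk on its own side. The fundamental groups of the sides have only been replaced by quotients, compatibly with $u$. Hence both map isomorphically onto $\pi$.
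\end{proof}

\begin{claim}\label{c:link}
There is a framed link $L\subset\Int H'$ on which surgery yields $H$ rel boundary, with the following properties. Let $c\subset H$ be the dual link.
\begin{enumerate}
\item The components of $L$ are null-homotopic in $U_+$, and those of $c$ are null-homotopic in $H$.
\item The restrictions of $u$ and $\varphi$ to $V_0:=H'\setminus\nu(L)=H\setminus\nu(c)$ are homotopic rel $\partial H$.
\end{enumerate}
\end{claim}

\begin{proof}
The closed 3-manifold $-H'\cup(\partial H\times I)\cup H$ maps to $B\pi$ by $u$ and $\varphi$, and $U_+$ shows that it is null-homologous. Since $\Omega_3^{SO}(B\pi)\cong H_3(B\pi;\Z)$, there is a smooth cobordism $\mathcal B$ from $H'$ to $H$ rel boundary over which this map extends. By connected sums and surgeries on circles, we may assume that $\mathcal B$ is connected and that $\pi_1(\mathcal B)\to\pi$ is an isomorphism.

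Take a handle decomposition of $\mathcal B$ on $H'$ without 0- and 4-handles. The union of $H'\times I$ and the 1-handles is a boundary connected sum of $H'\times I$ and copies of $S^1\times B^3$. Since $\pi_1(H')\to\pi_1(\mathcal B)$ is surjective, we can slide the feet of the 1-handles so that the circles $S^1\times0$ are null-homotopic in $\mathcal B$. Surgery on these circles replaces the 1-handles with 2-handles and preserves $\pi_1(\mathcal B)$. The same argument, starting from $H$, replaces the 3-handles.

Let $L$ be the attaching link of the 2-handles. The components of $L$ and $c$ bound the cores and cocores, so they are trivial in $\pi$. This proves (1). The product $V_0\times I\subset\mathcal B$ gives the homotopy in (2).
\end{proof}

\begin{claim}\label{c:V}
After a modification in $\Int U$, there is a good wall $V$ which is obtained from $H$ and $c$ as in Lemma~\ref{section}, for some $k$. It contains $V_0\subset H'$, and $u$ is trivial on the fundamental group of each copy of $E_k$.
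\end{claim}

\begin{proof}
After blow-ups, the components $L_i$ of $L$ bound disjoint embedded disks in $U_+$ which have dual spheres and miss the blocks. A neighborhood of the $i$-th disk is a 2-handle attached to $U_-$ along $L_i$. Let $m_i$ be the given framing of $L_i$ minus the framing of this handle, and choose $k\geq1$ with $k\geq m_i+2$ for all $i$.

Apply Lemma~\ref{supply} in $P_0$ with $R_i=R(k,m_i)$. Join each $R_i$ to $H'$ near $L_i$ by an arc in $U_+$. Let $\widetilde U$ be the union of $U_-$, the 2-handles, the $R_i$, and thin neighborhoods of these arcs. The dual spheres and Lemma~\ref{supply} show that $u$ induces an isomorphism $\pi_1(U\setminus\widetilde U)\to\pi$.

In the handle decomposition of $\widetilde U$, slide the 2-handle on $L_i$ once over the 2-handle of $R_i$, along the $i$-th arc. Let $U_-'\subset\widetilde U$ be the submanifold obtained by then omitting the 2-handles of the $R_i$. It is the boundary connected sum of $U_-$ and copies of $W_k$, with 2-handles attached along the knots $L_i\#J_k$. Framings add under the slide. So the framing of $L_i\#J_k$ is the sum of the given framing of $L_i$ and the 0-framing of $J_k$.

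Let $V$ be the wall bounding $U_-'$. Integral surgery on a connected sum of knots is the union of the two knot exteriors, with meridian glued to meridian and framing curve glued to framing curve. Hence $V$ is the union of $V_0$ and copies of $E_k$, where the longitude of $J_k$ is glued to the framing curve of $L_i$. That curve is a meridian of $c$, as required. Each copy of $E_k$ is homotopic into the contractible manifold $W_k$, so $u$ is trivial on its fundamental group.

Since $W_k$ is contractible and the $L_i$ are trivial in $\pi_1(U_-)\cong\pi$, we have $\pi_1(U_-')\cong\pi$. The other side of $V$ is obtained from the closure of $U\setminus\widetilde U$ by attaching the omitted 2-handles upside down. Its fundamental group is a quotient of $\pi_1(U\setminus\widetilde U)$ through which the isomorphism to $\pi$ factors. Thus $V$ is good.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cut}]
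Embed the manifold $V$ of Claim~\ref{c:V} in $H\times(-1,1)\subset X$ by Lemma~\ref{section}. This gives (1). Let $S_\pm$ be its sides in the bicollar, and let $U_\pm$ now denote the sides of $V$ in $U$.

The two embeddings of $V$ correspond under $h$ near $\partial V$. Together with the restriction of $h$ to the boundary of the bicollar, they define homeomorphisms
\[
f_\pm\colon\partial S_\pm\longrightarrow\partial U_\pm .
\]
These preserve orientation, because $\mathcal B$ is an oriented cobordism from $H'$ to $H$.

Put $s=\varphi\circ\pr_H$. By Lemma~\ref{section}(2), $s$ induces isomorphisms $\pi_1(S_\pm)\to\pi$. We claim that $u\circ f_\pm\simeq s|_{\partial S_\pm}$. The two maps agree outside $V$, and they are homotopic on $V_0$ rel $\partial H$ by Claim~\ref{c:link}(2). After extending this homotopy, we may assume that they differ only on the copies of $E_k$. Both maps are trivial on $\pi_1(E_k)$: for $u$ this is Claim~\ref{c:V}, and for $s$ it follows from Lemma~\ref{section}(1) and Claim~\ref{c:link}(1). Since $\partial E_k$ is connected, they lift to maps into the contractible universal cover of $B\pi$ which agree on $\partial E_k$. They are therefore homotopic rel $\partial E_k$, and the claim follows.

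Write $U_\pm=U^0_\pm\#\widehat P_\pm$, and apply Proposition~\ref{kreck} to $S_\pm$ and $U_\pm^0$. By Corollary~\ref{split}(2) and Theorem~\ref{freedman}(1), we can modify $P_\pm$ so that $\widehat P_\pm$ has $\CP^2\#k'(S^2\times S^2)$ as a connected summand, for any given $k'$. Consequently $f_\pm$ extends to a homeomorphism
\[
S_\pm\#Q_\pm\longrightarrow U_\pm
\]
with $Q_\pm$ closed and simply connected.

We can take these homeomorphisms to be diffeomorphisms near $V$ and equal to $h$ near $\partial H\times[-1,1]$. To do so, first extend the identification of the two copies of $V$ to smooth bicollars, compatibly with $h$. Then run the preceding argument on the complement of a thin closed collar neighborhood of $V\cup(\partial H\times[-1,1])$. Removing this collar does not change the homeomorphism types of $S_\pm$ and $U_\pm$.

Define $h'$ by these homeomorphisms on the bicollar and by $h$ elsewhere. Its blocks are the punctured $Q_\pm$ and the old blocks outside $U$. The map $h'$ is a smooth embedding near $M\cup\nu(V)$ if $\nu(V)$ is thin. Finally, every component of $X\setminus(M\cup\nu(V))$ contains a component of $X\setminus(M\cup H\times[-1,1])$, and hence an active ball. This proves (2).
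\end{proof}

\subsection{Subdivision}
Fix a smooth embedding $X\subset\R^d$, and measure diameters in $\R^d$.

\begin{cor}\label{small}
For any $\varepsilon>0$, every model of $M$ extends to a model of a domain $M'\supset M$ such that:
\begin{enumerate}
\item each component of $X\setminus M'$ has diameter less than $\varepsilon$;
\item each component of $X\setminus M$ contains at least two components of $X\setminus M'$.
\end{enumerate}
\end{cor}

\begin{proof}
First apply Theorem~\ref{cut} to the boundary of a small smooth ball in each component of $X\setminus M$. This gives (2), and further applications preserve it.

Let $N$ be the closure of the complement of the current domain, and $x$ a coordinate function on $\R^d$. Given $\eta>0$, choose a finite $\eta$-dense set of values $a$ in an interval containing $x(X)$, all regular for $x|_N$ and $x|_{\partial N}$. The components of the level sets $N\cap x^{-1}(a)$ have disjoint bicollars on which $x=a+\eta' t$, where $t$ is the bicollar coordinate and $0<\eta'<\eta$. Apply Theorem~\ref{cut} to these components one at a time.

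A path in $N$ from $\{x<a-\eta\}$ to $\{x>a+\eta\}$ crosses one of the bicollars from end to end, and so meets one of the new hypersurfaces. Hence $x$ varies by at most $4\eta$ on each remaining component. Repeating this for all $d$ coordinates with $4\eta\sqrt d<\varepsilon$ gives (1).
\end{proof}

\section{Construction of the Cantor set}\label{s:main}

In this section, we prove Theorem~\ref{main}. Apply Proposition~\ref{skeleton} to the model in Lemma~\ref{start}. We obtain a domain $M_1$ and a model $(Z_1,h_1)$ with $h_1^*c_1(Z_1)=\kappa$. Since surfaces can be moved off a 1-handlebody, Proposition~\ref{skeleton}(2) shows that $H_2(M_1;\Z)\to H_2(X;\Z)$ is surjective.

Suppose that a model $(Z_n,h_n)$ of $M_n$ is given. Corollary~\ref{small} with $\varepsilon=1/n$ extends it to a model of a domain $M_n'$. Then Proposition~\ref{skeleton} extends it to a model $(Z_{n+1},h_{n+1})$ of a domain $M_{n+1}$. Let $K_n\subset X\setminus M_n'$ and $g_n$ be the 1-handlebody and the homeomorphism given by the latter step. We define
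\[
C:=X\setminus\bigcup_{n\geq1}M_n=\bigcap_{n\geq1}(X\setminus\Int M_n).
\]

\begin{lem}\label{tame}
The set $C$ is a tame Cantor set.
\end{lem}

\begin{proof}
Each of the nested compact sets $X\setminus\Int M_n$ has finitely many components. Their diameters tend to zero, and each contains at least two components of the next set. Hence $C$ is a Cantor set.

For tameness, it suffices to find, in each component $O$ of $X\setminus M_n$, a flat ball whose interior contains $C\cap O$. The set $O\setminus\Int M_{n+1}$ is compact. So there is $m>n$ such that each of its subsets of diameter less than $1/m$ lies in a coordinate ball in $O$. In particular, every component of the 1-handlebody $K_m\cap O$ is null-homotopic in $O$.

Since $O$ is connected and homotopy implies isotopy for graphs in a 4-manifold, $K_m\cap O$ lies in the interior of a smooth ball $\beta\subset O$. The homeomorphism $g_m$ preserves $O$ by Proposition~\ref{skeleton}(1). Therefore $g_m(\beta)$ is a flat ball in $O$, and
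\[
C\cap O\subset g_m(K_m\cap O)\subset\Int g_m(\beta).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Any compact subset of $X\setminus C$ lies in $\Int M_n$ for some $n\geq2$. The manifold $Z_n$ contains at least two active blocks, so $b^+(Z_n)>1$. This proves (1).

Suppose that a closed connected hypersurface $Y\subset\Int M_n$ separates $C$. Each side of $Y$ contains a point of $C$. It therefore contains a whole component of $X\setminus M_n$, and hence an active ball. Thus the smooth hypersurface $h_n(Y)$ divides $Z_n$ into two parts, each of which contains an active block and has $b^+>0$. Now (2) follows from Theorem~\ref{sw}(1).

The embeddings $h_n$ and $h_1$ agree near $M_1$, and the symplectic form has not been changed near their image. Since $M_1$ carries $H_2(X;\Z)$, we have $h_n^*c_1(Z_n)=\kappa$. If $\Sigma\subset\Int M_n$ is as in (3), then $h_n(\Sigma)$ is a homologically non-trivial smooth surface with the same self-intersection. Theorem~\ref{sw}(2) gives the required inequality.
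\end{proof}

\section{Applications}\label{s:app}

\subsection{Cantor sets and arcs in $S^4$}

\begin{proof}[Proof of Corollary~\ref{insep}]
Apply Theorem~\ref{main}(2) with $X=S^4$. This gives the assertions about smooth spheres and smooth balls. The interior of a PL ball is diffeomorphic to $\R^4$, since a PL 4-manifold has a unique compatible smoothing. If the boundary of the ball misses $C$, then the part of $C$ inside it is compact, and so lies in a smooth ball in that interior. Hence the PL case reduces to the smooth case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{continuum}]
Regard the set $C$ of Corollary~\ref{insep} as a subset of $\R^4$. Let $C_0\subset\R^4$ be the middle-thirds set in a segment. It is defined by round balls $\beta_w$, indexed by finite binary words, such that $\beta_{w0}$ and $\beta_{w1}$ are disjoint and lie in $\Int\beta_w$. For each $w$, choose a round ball in $\Int\beta_w\setminus(\beta_{w0}\cup\beta_{w1})$, and place a scaled copy $C_w$ of $C$ in its interior.

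For a non-empty closed subset $A\subset C_0$, put
\[
C_A:=A\cup\bigcup_{\beta_w\cap A\neq\emptyset}C_w .
\]
This is a Cantor set. The balls $\beta_w$ with $w$ of a fixed large length cover all of $C_A$ except for finitely many of the tame sets $C_w$, which are disjoint from these balls. Hence $C_A$ is tame.

Call a point of $C_A$ \emph{inseparable} if it has a neighborhood in $C_A$ which is separated by no smooth 3-sphere in $S^4\setminus C_A$. The points of each $C_w$ are inseparable by Corollary~\ref{insep}. Every neighborhood of a point of $A$ contains some $C_w$, and a round sphere separates $C_w$ from that point. So $A$ is exactly the set of points which are not inseparable.

The end compactification of $S^4\setminus C_A$ is $S^4$. A diffeomorphism $S^4\setminus C_A\to S^4\setminus C_{A'}$, of either orientation, therefore extends to a homeomorphism of $S^4$. The extension preserves inseparable points, and so restricts to a homeomorphism $A\to A'$. There are continuum many homeomorphism types of closed subsets of $C_0$ (\cite{Re62}), and the theorem follows.
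\end{proof}

\begin{proof}[Proof of Corollary~\ref{arc}]
Let $f$ be a homeomorphism of $S^4$ which carries the middle-thirds set in a segment to the set $C$ of Corollary~\ref{insep}. Let $\alpha$ be the image of the first third of the segment. Then $\alpha$ is a flat arc, and $S^4\setminus\alpha$ is homeomorphic to $\R^4$. If it were diffeomorphic to $\R^4$, the non-empty compact set $C\setminus\alpha$ would lie in the interior of a smooth ball missing $\alpha$. The boundary of this ball would separate $C$, a contradiction.
\end{proof}

\subsection{The minimal genus function}
We first record an elementary lemma.

\begin{lem}\label{union}
The union of two tame Cantor sets $C_1,C_2\subset X$ is a tame Cantor set.
\end{lem}

\begin{proof}
The union is compact and has no isolated points, so it suffices to cover it by small disjoint flat balls. Given $\varepsilon>0$, cover $C_1$ by the interiors of disjoint flat balls $\beta_i$ of diameter less than $\varepsilon/3$. Put $F=\bigcup_i\partial\beta_i$. Cover $C_2$ by the interiors of disjoint flat balls whose diameters are less than both $\varepsilon/3$ and the distance from $C_1$ to $F$.

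Those balls of the second family which meet $F$ are disjoint from $C_1$. Inside each of them, shrink the part of $C_2$ towards a point outside $F$. We obtain a homeomorphism $f$ which fixes $C_1$, moves points by less than $\varepsilon/3$, and satisfies $f(C_2)\cap F=\emptyset$. The balls $f^{-1}(\beta_i)$ cover $C_1$ and have diameter less than $\varepsilon$, and their boundaries miss $C_2$. The rest of $C_2$ is at positive distance from them, so it is covered by small disjoint flat balls which miss them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{genus}]
We may assume $b_2(X)>0$. The characteristic classes span $H^2(X;\R)$ and are closed under multiplication by odd integers. So there are characteristic classes $\kappa_1,\dots,\kappa_r$ such that
\[
\max_i|\langle\kappa_i,a\rangle|\geq2\|a\|\qquad\text{for all } a\in H_2(X;\R).
\]
Apply Theorem~\ref{main} to each $\kappa_i$ and each of the two orientations of $X$. Let $C$ be the union of the resulting $2r$ sets. It is a tame Cantor set by Lemma~\ref{union}.

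Let $\Sigma\subset X\setminus C$ be a closed connected surface. There is nothing to prove if $[\Sigma]=0$. Otherwise, orient $X$ so that $\Sigma\cdot\Sigma\geq0$. Theorem~\ref{main}(3) gives
\[
2g(\Sigma)-2\geq\max_i|\langle\kappa_i,[\Sigma]\rangle|\geq2\|[\Sigma]\|.\qedhere
\]
\end{proof}

\subsection{Scalar curvature}
We use the following result of Cecchini, R\"ade and Zeidler.

\begin{thm}[{\cite[Theorem~4.1]{CRZ23}}]\label{crz}
Let $O$ be a connected orientable open manifold of dimension at most seven, whose space of ends is divided into two disjoint non-empty closed sets. Suppose that no closed hypersurface separating these two sets admits a metric of positive scalar curvature. If $O$ has a complete metric of non-negative scalar curvature, then it is isometric to $Y\times\R$ for a closed Ricci-flat manifold $Y$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{psc}]
The space of ends of $X\setminus C$ is $C$. Divide it into two disjoint non-empty closed sets, and let $Y$ be a closed hypersurface separating them. Since $X$ is simply connected, the graph dual to $Y$ is a tree. Hence some component of $Y$ separates $C$. By Theorem~\ref{main}(2), $Y$ admits no metric of positive scalar curvature. Since $X\setminus C$ has more than two ends, the conclusion follows from Theorem~\ref{crz}.
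\end{proof}

\end{document}
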